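\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\fG}{\mathfrak G}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\Cs}{C^{\oplus}}
\newcommand{\Cp}{C^{\Pi}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\HR}{HR}
\DeclareMathOperator{\HX}{HX}
\DeclareMathOperator{\HC}{HC}
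\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\DRep}{DRep}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\gfd}{gfd}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{A Derived Procesi Theorem over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived invariants of a derived representation scheme are computed by characters, integrally and in all homological degrees. Let $X$ be a connected space of finite type and $G$ a split reductive group. We show that the cohomology of the structure sheaf of the derived stack of $G$-local systems on $X$ is the homology of the derived excursion algebra of $\Omega X$. For $G=\GL_n$ and $\SL_n$ this holds over every commutative ring. For other $G$ it holds after inverting the bad primes and the order of $\pi_1(G_{\rm der})$. In particular, the stack has no higher cohomology, and for $\GL_n$ its ring of functions represents Chenevier's determinants of $\pi_1(X)$. The representation homology of $X$ is allowed to be unbounded.
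\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a finitely generated group and $\Rep_n(\pi)$ the affine scheme of its $n$-dimensional representations. In characteristic zero, Procesi's theorem \cite{Pr} says that the traces of elements of $\pi$ generate the ring $\cO[\Rep_n(\pi)]^{\GL_n}$. The proof has two steps. For a free group, the statement is the invariant theory of matrices. One then passes to a quotient of the free group, using the exactness of the functor of invariants. By a theorem of Donkin \cite{Do}, the first step works over $\Z$, provided that all coefficients of the characteristic polynomial are used. The second step breaks down, because $\GL_n$ has cohomology. What remains over a general ring is a homomorphism
\begin{equation}\label{class}
\Det_n(\pi)\,\to\,\cO[\Rep_n(\pi)]^{\GL_n}
\end{equation}
from the ring representing Chenevier's $n$-dimensional determinants of $\pi$ \cite{Ch}. It is an adequate homeomorphism on spectra \cite[Theorem 2.20]{WE}, so it identifies the two rings up to nilpotents and $p$-th powers. The purpose of this paper is to show that the discrepancy disappears once both sides are derived.

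We use the framework of Berest and Ramadoss \cite{BR}. Let $k$ be a commutative ring, $G$ a split connected reductive group, and $\fG$ the category of finitely generated free groups. A homotopy simplicial group $\Gamma$, which is a model for the loop space of $X=B\Gamma$, defines a complex $k[\Gamma]$ of right $\fG$-modules. The coordinate rings $\cO(G^m)$ form a left $\fG$-module. The \emph{representation homology}
\[
\HR_*(\Gamma,G)\,=\,\Tor^{\fG}_*(k[\Gamma],\,\cO(G^\bullet))
\]
is the homology of the derived representation scheme $\DRep_G(\Gamma)$ (see \cite{BRY}). In \cite{BR}, derived character maps $\HC_*(k[\Gamma])\to\HR_*(\Gamma,G)$ are constructed over any $k$. For $\GL_1$ they are given a topological interpretation, again over any $k$. In higher rank, they are shown to generate the invariants when $k$ is a field of characteristic zero, $X$ is simply connected and $n\to\infty$. This leaves the question of how much of the invariant theory of $\DRep_G(\Gamma)$ is accounted for by characters at finite rank, for actual groups, and over $\Z$.

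There are two natural ways to derive the ring of invariants. The first is to take invariants for free groups, where they are understood, and to extend by homological algebra:
\begin{equation}\label{HX}
\HX_*(\Gamma,G)\,:=\,\Tor^{\fG}_*(k[\Gamma],\,\cO(G^\bullet)^G)\,.
\end{equation}
We call \eqref{HX} the \emph{character homology} of $\Gamma$. It is the homology of the ring of derived pseudo-representations, or derived excursion algebra, of \cite{Zh,FS}. Its degree zero part is the algebra $\Exc(\pi_1X,G)$ of V.~Lafforgue's excursion operators \cite{La}. The second way is to take the cohomology of the structure sheaf of the derived stack of local systems $\Loc_G(X)=[\DRep_G(\Gamma)/G]$. The two are related by a natural map
\begin{equation}\label{comp}
\HX_i(\Gamma,G)\,\to\,H^{-i}(\Loc_G(X),\cO)\,,\qquad i\in\Z\,.
\end{equation}
If $\Q\subset k$, both sides are $\HR_i(\Gamma,G)^G$. In general, the left-hand side vanishes for $i<0$ by definition. The right-hand side involves the rational cohomology groups $H^s(G,\HR_t(\Gamma,G))$ for all $s$ and $t$ with $t-s=i$, of which there are infinitely many.

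Let $N_G$ be the product of the primes that are bad for $G$ or divide the order of $\pi_1(G_{\rm der})$. (The prime $2$ is bad outside type $A$, the prime $3$ in exceptional types, and $5$ in type $E_8$.) Thus $N_G=1$ for $\GL_n$ and $\SL_n$. A space has \emph{finite type} if it is weakly equivalent to a CW complex with finitely many cells in each dimension. Our main result is the following.

\begin{theorem}\label{main}
Suppose that $N_G$ is invertible in $k$ and that $X=B\Gamma$ has finite type. Then \eqref{comp} is an isomorphism for all $i\in\Z$. More generally, let $W$ be a representation of $G$ on a lattice of finite rank that has a good filtration, and let $\cW$ be the associated vector bundle on $\Loc_G(X)$. Then
\[
\Tor_i^{\fG}\big(k[\Gamma],\,(\cO(G^\bullet)\otimes W)^G\big)\ \xrightarrow{\ \sim\ }\ H^{-i}(\Loc_G(X),\cW)\,,\qquad i\in\Z\,.
\]
\end{theorem}

The theorem applies to every finite complex, and to the classifying spaces of all groups of type $F_\infty$, such as finite groups, arithmetic groups and mapping class groups. It has the following consequences for the stack.

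\begin{corollary}\label{cor}
Under the assumptions of Theorem~\ref{main}:
\begin{enumerate}
\item $H^i(\Loc_G(X),\cW)=0$ for all $i>0$.
\item $H^0(\Loc_G(X),\cO)\cong\Exc(\pi_1X,G)$. In particular, this ring depends only on the fundamental group of $X$.
\item The complex of derived sections of $\cW$ commutes with derived base change in $k$. If $k$ is Noetherian, each of its cohomology groups is a finitely generated module over the finitely generated $k$-algebra $\Exc(\pi_1X,G)$.
\end{enumerate}
\end{corollary}

For the general linear group we obtain the integral form of Procesi's theorem announced in the title. Let $\mathcal V$ be the tautological bundle on $\Loc_{\GL_n}(X)$, and let $\CH_n(\pi)$ be the universal Cayley--Hamilton algebra of degree $n$ of the group $\pi$ (see Section~\ref{sdet}).

\begin{theorem}\label{GL}
Let $X$ be a connected space of finite type with fundamental group $\pi$. Over any commutative ring,
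\[
H^0(\Loc_{\GL_n}(X),\cO)\,\cong\,\Det_n(\pi)\,,\qquad
H^0(\Loc_{\GL_n}(X),\mathcal End\,\mathcal V)\,\cong\,\CH_n(\pi)\,.
\]
For $X=(S^1)^d$, restriction to the diagonal torus $T\subset\GL_n$ is an isomorphism of the first ring onto $\cO(T^d)^{S_n}$.
\end{theorem}

Thus every function on the derived stack is a polynomial in the coefficients of characteristic polynomials, and the identities of a determinant are the only relations. The last assertion is a Chevalley restriction theorem for any number of commuting matrices in any characteristic. For the underived commuting scheme in characteristic $p$, Vaccarino \cite{Va1} proved the corresponding statement modulo nilpotents.

Theorem~\ref{main} also allows explicit computation. In Section~\ref{ssph} we show that, for $q\ge2$ and $k=\Z$,
\begin{equation}\label{sph}
H^{1-q}(\Loc_{\GL_n}(S^q),\cO)\ \cong\ \Z\ \oplus\bigoplus_{p\ \mathrm{prime},\ r\ge1,\ p^r\le n}\Z/p\,.
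\end{equation}
It follows that the stabilization theorem of \cite{BR} does not hold for derived invariants in characteristic $p$.

The closest earlier result is due to Fargues and Scholze \cite[Theorem VIII.3.6]{FS}. They prove that the excursion algebra computes the derived functions on the stack of $\ell$-adic Langlands parameters of a local field, when $\ell$ does not divide the order of the torsion of $\pi_1(G)$. The tame Weil group has a single defining relation, and their proof rests on the resulting boundedness. That method also covers finite $2$-complexes, and we owe to it the view of \eqref{comp} as a question of convergence. Zhu \cite[\S2]{Zh} introduced derived pseudo-representations of arbitrary groups, and the comparison for general groups has been available in characteristic zero (see also \cite{GLR}). The new case here is that of cells of dimension at least three, possibly infinitely many. The stack is then in general not quasi-smooth, and $\HR_*(\Gamma,G)$ is unbounded already for $X=S^3$. Our theorem does not contain that of \cite{FS}, which allows Galois twists and bad primes.

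The two sides of \eqref{comp} are the direct sum and the direct product totalizations of one double complex. Their agreement is not formal: it fails for $G=\PGL_2$ and $X=S^2$ in characteristic $2$ (Proposition~\ref{pgl}). To prove it, we filter the simplicial ring of $\DRep_G(\Gamma)$ by the powers of the ideal of the classical representation scheme. The main observation is that the graded pieces have good filtration dimension bounded independently of both the simplicial degree and the power of the ideal. The Artin--Rees lemma then reduces the problem to the individual graded pieces. Each of these is a complex built from a single module, and such complexes can be treated by d\'evissage over its endomorphism ring.

The paper is organized as follows. Section~\ref{S2} collects the results we need on good filtrations and finite generation. In Section~\ref{S3} we introduce convergent complexes of $G$-modules and prove two criteria for convergence. Theorem~\ref{main} and Corollary~\ref{cor} are proved in Section~\ref{S4}. Section~\ref{S5} contains the proof of Theorem~\ref{GL}, the computation \eqref{sph}, and the counterexample for $\PGL_2$.

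\section{Good Filtrations and Finiteness Theorems}\label{S2}

In this section we state the theorems on rational cohomology that will be used, and deduce two lemmas of Artin--Rees type. The results are known or standard.

\subsection{Notation and conventions}
The group $G$ is defined over $\Z$, and we use the same letter for its base changes. Its Lie algebra is $\g$. A $G$-module is a comodule over $\cO(G)$. Its cohomology $H^*(G,P)$ is computed by the Hochschild complex $P\otimes\cO(G)^{\otimes\bullet}$, and $P$ is \emph{acyclic} if $H^s(G,P)=0$ for $s>0$. If $G$ acts on a commutative algebra $A$, an $(A,G)$-module is an $A$-module with a compatible $G$-module structure. It is \emph{finite} if it is finitely generated over $A$.

A tower $\{P_m\}$ of modules is \emph{pro-zero} if for every $m$ some transition map $P_{m'}\to P_m$ vanishes. This property passes to subobjects, quotients and extensions, and it is preserved by additive functors. We do not distinguish a simplicial module from its unnormalized chain complex.

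\subsection{Good filtrations}
A \emph{good filtration} is an exhaustive ascending filtration whose quotients are direct sums of dual Weyl modules $\nabla(\lambda)$.

\begin{theorem}\label{good}
\begin{enumerate}
\item Over $\Z$ or a field, a module with a good filtration is acyclic, and a tensor product of modules with good filtrations has a good filtration. The algebra $\cO(G)$, with the conjugation action, has a good filtration.
\item Over a field in which $N_G$ is invertible, $\Sym(\g^*)$ has a good filtration.
\end{enumerate}
\end{theorem}

Part (1) is due to Kempf, Donkin, Koppinen and Mathieu; see \cite[II.4 and Appendix B]{Ja}. Part (2) is \cite[4.4]{AJ} when $G$ is semisimple and simply connected (see also \cite[II.4.22]{Ja}). In general, good filtrations can be tested on the simply connected cover of $G_{\rm der}$. The assumption on $\pi_1(G_{\rm der})$ identifies its Lie algebra with $\g'=\mathrm{Lie}(G_{\rm der})$. Finally, $\Sym(\g^*)$ is filtered by copies of $\Sym(\g'^*)$, because $G$ acts trivially on $\g/\g'$.

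\begin{theorem}\label{CFG}
Let $k$ be Noetherian, $A$ a finitely generated commutative $k$-algebra with a $G$-action, and $P$ a finite $(A,G)$-module.
\begin{enumerate}
\item The $k$-algebra $A^G$ is finitely generated, and each $H^s(G,P)$ is a finitely generated $A^G$-module.
\item If $k$ is a field, then $H^*(G,P)$ is a finitely generated module over $H^*(G,A)$.
\end{enumerate}
\end{theorem}

Part (1) is proved in \cite{FvdK} and \cite[\S10]{vdK}. Part (2) is the theorem of Touz\'e and van der Kallen \cite{TvdK}, applied to the square-zero extension $A\oplus P$.

Over a field, write $\gfd(P)\le c$ if $H^s(G,P\otimes W)=0$ for all $s>c$ and all modules $W$ with a good filtration. The following consequence is due to van der Kallen.

\begin{corollary}\label{gfd}
In Theorem~\ref{CFG}, suppose that $k$ is a field and $A$ has a good filtration. Then $\gfd(P)<\infty$.
\end{corollary}

\begin{proof}
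Let $B=\bigoplus_\lambda\nabla(\lambda)$ be the finitely generated algebra of functions on $G/U$, where $U$ is a maximal unipotent subgroup. The algebra $H^*(G,A\otimes B)$ is concentrated in degree zero. So the finitely generated graded module $H^*(G,P\otimes B)$ vanishes above some degree $c$. This bound holds for each $P\otimes\nabla(\lambda)$, and hence for each $P\otimes W$.
\end{proof}

\subsection{Two Artin--Rees lemmas}

\begin{lemma}\label{AR}
Let $S$ be a simplicial commutative ring with each $S_j$ Noetherian, and let $P$ be a simplicial $S$-module with each $P_j$ finitely generated over $S_j$.
\begin{enumerate}
\item Each $H_t(P)$ is a finitely generated $H_0(S)$-module.
\item Let $J\subset S$ be a simplicial ideal such that the image of $J_0$ in $H_0(S)$ is nilpotent. Then $\{H_t(J^dP)\}_d$ is pro-zero for each $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $H_t(P)=\pi_t(P)$ is a quotient of the $S_t$-submodule $Z=\bigcap_i\ker d_i$ of $P_t$. Two elements $a,a'\in S_t$ with the same image in $H_0(S)$ are homotopic as maps $\Delta^t\to S$. Multiplying a homotopy by $z\in Z$ gives a homotopy from $az$ to $a'z$ relative to the boundary. So $S_t$ acts on $H_t(P)$ through $H_0(S)$, and (1) follows.

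For (2), replacing $P$ by $J^{d_0}P$, it suffices to show that $H_t(J^dP)\to H_t(P)$ vanishes for large $d$. Some power $J_t^e$ kills $H_t(P)$. By the Artin--Rees lemma, $Z\cap J_t^dP_t\subset J_t^eZ$ for large $d$.
\end{proof}

The next lemma is a form of the theorem on formal functions, with Grothendieck's proof.

\begin{lemma}\label{FF}
Let $A$ and $P$ be as in Theorem~\ref{CFG}. Let $I\subset A$ be a $G$-stable ideal and $\fa=I^G$.
\begin{enumerate}
\item For each $r$, we have $(I^dP)^G\subset\fa^rP^G$ for all large $d$.
\item If $P$ is acyclic, then $\{H^s(G,I^dP)\}_d$ is pro-zero for each $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem~\ref{CFG}(1) to the Rees algebra $\bigoplus I^d$ and the module $\bigoplus I^dP$. The graded algebra $B=\bigoplus(I^d)^G$ is generated over $A^G$ by elements of degrees between $1$ and some $\delta$. Splitting off $r$ factors from a monomial in these generators, we get
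\begin{equation}\label{rees}
(I^{d'})^G\subset\fa^r\,(I^d)^G\qquad\text{for }d'\ge d+r\delta\,.
\end{equation}
The graded $B$-module $\bigoplus_dH^s(G,I^dP)$ is generated in degrees at most some $e$. For $s=0$, this and \eqref{rees} give (1).

Let $s>0$ and let $P$ be acyclic. For $e'\le e$, the group $H^s(G,I^{e'}P)$ is a quotient of $H^{s-1}(G,P/I^{e'}P)$, so it is killed by $\fa^e$. For $d'\ge d+e$, the image of $H^s(G,I^{d'}P)$ in $H^s(G,I^dP)$ is spanned by the images of the maps induced by multiplications
\[
a:\ I^{e'}P\to I^dP\,,\qquad e'\le e,\quad a\in(I^{d'-e'})^G.
\]
For large $d'$, \eqref{rees} gives $a\in\fa^e(I^d)^G$, so all these maps vanish on $H^s$.
\end{proof}

\section{Convergent Complexes}\label{S3}

An unbounded complex of $G$-modules has two kinds of hypercohomology. In positive characteristic they can differ; compare Neeman's examples of derived categories that are not left complete \cite{Ne}. In this section we give two sufficient conditions for their agreement, Propositions~\ref{filt} and~\ref{lin}. All complexes of $G$-modules are chain complexes in non-negative degrees.

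\subsection{Two totalizations}
For such a complex $M$, let $\Cs(M)$ and $\Cp(M)$ be the two totalizations of its Hochschild double complex:
\[
\Cs(M)_i=\bigoplus_{t-s=i}M_t\otimes\cO(G)^{\otimes s}\,,\qquad
\Cp(M)_i=\prod_{t-s=i}M_t\otimes\cO(G)^{\otimes s}\,.
\]
Both are exact in $M$. The increasing filtration of $\Cs(M)$ by $t$ is bounded below and exhaustive, so it gives a convergent spectral sequence
\begin{equation}\label{ssA}
H_t\big(H^s(G,M_\bullet)\big)\ \Rightarrow\ H_{t-s}\,\Cs(M)\,.
\end{equation}
In particular, $M^G\to\Cs(M)$ is a quasi-isomorphism if all $M_t$ are acyclic. If $M$ is bounded, then $\Cs(M)=\Cp(M)$, and there is also a spectral sequence with finitely many rows
\begin{equation}\label{ssB}
H^s(G,H_t(M))\ \Rightarrow\ H_{t-s}\,\Cs(M)\,.
\end{equation}

Let $\tau_mM\subset M$ be the subcomplex equal to $M_t$ in degrees $t\ge m+2$, to the cycles in degree $m+1$, and to zero below. The quotient $M/\tau_mM$ is bounded and has the homology of $M$ in degrees $\le m$. Put
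\[
T^m_i(M)\,:=\,H_i\,\Cs(\tau_mM)\,.
\]
There is a long exact sequence
\begin{equation}\label{les}
\cdots\to H_{i+1}\Cs(M/\tau_mM)\to T_i^m(M)\to H_i\Cs(M)\to H_i\Cs(M/\tau_mM)\to\cdots
\end{equation}

\begin{definition}
The complex $M$ is \emph{convergent} if $\{T_i^m(M)\}_m$ is pro-zero for every $i\in\Z$.
\end{definition}

\begin{lemma}\label{conv}
If $M$ is convergent, then $\Cs(M)\to\Cp(M)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The complex $\Cp(M)$ is the limit of the tower of surjections $\{\Cs(M/\tau_mM)\}_m$. By \eqref{les}, the map from the constant tower $H_i\Cs(M)$ to $\{H_i\Cs(M/\tau_mM)\}_m$ has pro-zero kernel and cokernel. So the latter tower has limit $H_i\Cs(M)$ and vanishing $\varprojlim^1$. Now apply the Milnor sequence.
\end{proof}

\subsection{Decreasing filtrations}

\begin{lemma}\label{ext}
Let $0\to M'\to M\to M''\to0$ be exact, with $M''$ convergent. For all $i$ and $m$ there is $m'\ge m$ such that
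\[
\im\big(T_i^{m'}(M)\to T_i^m(M)\big)\ \subset\ \im\big(T_i^m(M')\to T_i^m(M)\big)\,.
\]
In particular, an extension of convergent complexes is convergent.
\end{lemma}

\begin{proof}
Let $L$ be the image of $\tau_mM$ in $M''$. Then $0\to\tau_mM'\to\tau_mM\to L\to0$ is exact, and $\tau_{m+1}M''\subset L$. Choose $m'>m$ so that $T_i^{m'}(M'')\to T_i^{m+1}(M'')$ vanishes. The composite $T_i^{m'}(M)\to T_i^m(M)\to H_i\Cs(L)$ factors through this map, so it is zero. This proves the inclusion. For the last statement, given $m_0$, apply the inclusion to an $m$ for which $T_i^m(M')\to T_i^{m_0}(M')$ vanishes.
\end{proof}

\begin{proposition}\label{filt}
Let $M=F^0\supset F^1\supset\cdots$ be subcomplexes of $G$-modules. Suppose that:
\begin{enumerate}
\item[(a)] $\{H_t(F^d)\}_d$ is pro-zero for each $t$;
\item[(b)] $\{H_i\Cs(F^d)\}_d$ is pro-zero for each $i$;
\item[(c)] each $F^d/F^{d+1}$ is convergent.
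\end{enumerate}
Then $M$ is convergent.
\end{proposition}

\begin{proof}
Fix $i$ and $m$. By (a) and \eqref{ssB}, the tower $\{H_{i+1}\Cs(F^d/\tau_mF^d)\}_d$ is pro-zero. By (b) and \eqref{les}, so is $\{T_i^m(F^d)\}_d$. Choose $d$ such that $T_i^m(F^d)\to T_i^m(M)$ vanishes. By (c) and Lemma~\ref{ext}, the complex $M/F^d$ is convergent. Applying Lemma~\ref{ext} to $0\to F^d\to M\to M/F^d\to0$, we find $m'$ such that $T_i^{m'}(M)\to T_i^m(M)$ vanishes.
\end{proof}

\subsection{Complexes built from one module}

\begin{proposition}\label{lin}
Let $k$ be a field, $A$ a finitely generated commutative $G$-algebra with a good filtration, and $P$ a finite $(A,G)$-module. Let $M$ be a complex of $(A,G)$-modules, each term of which is a direct summand of a finite direct sum of copies of $P$. Then $M$ is convergent.
\end{proposition}

\begin{proof}
Put $S=A^G$ and $E=\End_{A,G}(P)$. If $V\subset P$ is a finite-dimensional $G$-submodule generating $P$, then $E$ embeds in $(V^*\otimes P)^G$. So $E$ is a finite $S$-algebra. The complex $L=\Hom_{A,G}(P,M)$ consists of finitely generated projective right $E$-modules, and $M=L\otimes_EP$.

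Let $\mathcal B$ be the abelian category of finite $(A,G)$-modules $Q$ equipped with a map of $S$-algebras $E\to\End_{A,G}(Q)$. Call $Q\in\mathcal B$ \emph{tame} if $L\otimes_EQ$ is convergent. The functor $L\otimes_E-$ is exact, so tame objects are closed under extensions. We show that every $Q\in\mathcal B$ is tame, by Noetherian induction on the closed subset $V(\mathrm{Ann}_SQ)$ of $\Spec S$.

\smallskip
\emph{Reductions.} The module $Q$ is killed by a product of primes containing $\mathrm{Ann}_SQ$. Filtering $Q$, we may assume that $\fp Q=0$ for a prime $\fp$, and that every object of $\mathcal B$ killed by $\fp$ and by an element of $S\smallsetminus\fp$ is tame. Since objects of $\mathcal B$ are finite over $A$, this covers every $Q'$ with $\fp Q'=0$ and $Q'_\fp=0$.

Let $\kappa$ be the residue field of $\fp$, and let $\fr\subset E$ be the preimage of the radical of the finite-dimensional algebra $E\otimes_S\kappa$. For large $e$ we have $(\fr^eQ)_\fp=0$, so $\fr^eQ$ is tame. Filtering by the powers of $\fr$, we may assume that $\fr Q=0$. The $S/\fp$-torsion submodule of $Q$ is also tame, so we may assume that $Q$ is torsion-free over $S/\fp$.

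\smallskip
\emph{The generic point.} Put $N=L\otimes_EQ$, and choose $c$ with $\gfd(Q)\le c$ (Corollary~\ref{gfd}). The module $Q_\fp$ is a module over the semisimple algebra $\bar E=(E\otimes_S\kappa)/\mathrm{rad}$. Since all $\bar E$-modules are projective,
\[
\tau_mN_\fp\,=\,\tau_m(L\otimes_E\bar E)\otimes_{\bar E}Q_\fp\,,
\]
and every term of this complex is a summand of a finite sum of copies of $Q_\fp$. These terms lie in degrees $t>m$ and have no cohomology in degrees $s>c$. Localization commutes with $\Cs$, so \eqref{ssA} gives
\[
T_i^m(N)_\fp=0\qquad\text{for }m\ge i+c\,.
\]

\smallskip
\emph{Conclusion.} The terms of $\tau_mN$ are finite $(A,G)$-modules, and all but one of them have no cohomology above degree $c$. By \eqref{ssA} and Theorem~\ref{CFG}(1), the $S$-module $T_i^m(N)$ is finitely generated. So for $m\ge i+c$ it is killed by some $f\in S\smallsetminus\fp$. The object $Q/fQ$ is tame. Apply Lemma~\ref{ext} to
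\[
0\to N\xrightarrow{\ f\ }N\to L\otimes_E(Q/fQ)\to0\,.
\]
For some $m'$, the image of $T_i^{m'}(N)$ in $T_i^m(N)$ lies in $f\,T_i^m(N)=0$. Hence $Q$ is tame.
\end{proof}

\section{Character Homology and the Stack of Local Systems}\label{S4}

In this section we prove Theorem~\ref{main}. We first restate it as the convergence of an explicit complex. We then prove convergence over a field, and finally pass to an arbitrary ring.

\subsection{The comparison map}\label{scomp}
Representation homology depends only on the homotopy type of $X=B\Gamma$ \cite[\S3.2]{BR}. The argument given there applies to any left $\fG$-module, and so to character homology. Since $X$ has finite type, a theorem of Kan \cite{Kan} lets us assume that $\Gamma$ is a simplicial group in which each $\Gamma_j$ is free on a finite basis, and the degeneracies map bases into bases. Put $\pi=\pi_0\Gamma=\pi_1X$ and
\[
Y_j=\Hom(\Gamma_j,G)\,,\qquad R_j=\cO(Y_j)\,,\qquad D_j=R_j^G\,,\qquad M_j=R_j\otimes W\,.
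\]
Then $R$ and $D$ are simplicial commutative algebras, $M$ is a simplicial $R$-module, and $H_0(R)=\cO(\Hom(\pi,G))$. The iterated degeneracies $R_0\to R_j$ commute with all simplicial operators, so $M$ is a complex of $(R_0,G)$-modules.

The right $\fG$-module $k[\Gamma_j]$ is representable. By the Yoneda lemma,
\[
\HR_*(\Gamma,G)=H_*(R)\,,\qquad
\Tor_*^{\fG}\big(k[\Gamma],(\cO(G^\bullet)\otimes W)^G\big)=H_*(M^G)\,.
\]
By Theorem~\ref{good}(1) and the universal coefficient theorem, each $M_j$ is acyclic over any $k$, and the formation of $M_j^G$ commutes with base change. Hence $M^G\to\Cs(M)$ is a quasi-isomorphism.

On the other hand, $\Loc_G(X)$ is the quotient of the derived affine scheme $\Spec R$ by $G$. By flat descent, the complex of derived sections of $\cW$ is the homotopy limit of the cosimplicial complex $M\otimes\cO(G)^{\otimes\bullet}$, which is $\Cp(M)$. The map in Theorem~\ref{main} is induced by the inclusion $M^G\subset\Cp(M)$. By Lemma~\ref{conv}, it therefore suffices to prove the following.

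\begin{theorem}\label{tech}
If $N_G$ is invertible in $k$, the complex $M=R\otimes W$ is convergent.
\end{theorem}

\subsection{The adic filtration}
In this subsection and the next, $k$ is a field in which $N_G$ is invertible. Let
\[
I_j=\ker\big(R_j\to H_0(R)\big)\,,\qquad \fa_j=I_j^G\,.
\]
Thus $I_j$ is the ideal of the classical scheme $\Hom(\pi,G)$ in $Y_j$. These ideals form simplicial ideals $I\subset R$ and $\fa\subset D$. We write $\gr^dM=I^dM/I^{d+1}M$.

\begin{lemma}\label{gr}
For each $j$ there are an integer $r_j$ and an isomorphism of graded $(R_0,G)$-modules
\[
\gr M_j\ \cong\ \gr R_0\,\otimes\,\Sym(\g^*)^{\otimes r_j}\otimes W\,.
\]
\end{lemma}

\begin{proof}
Let $\sigma:\Gamma_0\to\Gamma_j$ be the iterated degeneracy and $\partial:\Gamma_j\to\Gamma_0$ an iterated face map, so that $\partial\sigma=\mathrm{id}$. The basis of $\Gamma_j$ consists of the image under $\sigma$ of the basis of $\Gamma_0$, together with $r_j$ further elements $y$. Replacing each $y$ by $y\cdot\sigma\partial(y)^{-1}$, we get a basis whose further elements lie in $\ker\partial$. This basis gives an equivariant isomorphism $Y_j\cong Y_0\times G^{r_j}$ over $Y_0$, under which $\Hom(\pi,G)\subset Y_j$ becomes $\Hom(\pi,G)\times\{1\}$. So
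\[
R_j=R_0\otimes\cO(G^{r_j})\,,\qquad I_j=I_0\otimes\cO(G^{r_j})+R_0\otimes\fn\,,
\]
where $\fn$ is the ideal of the identity. Over a field, $\gr$ commutes with tensor products of filtered spaces. Since $G$ is smooth, $\gr_\fn\cO(G^{r_j})=\Sym(\g^*)^{\otimes r_j}$.
\end{proof}

The next proposition is the key estimate. It is the only place where the assumption on $N_G$ is used.

\begin{proposition}\label{unif}
There is a constant $c$ such that $H^s(G,I_j^dM_j)=0$ for all $s>c+1$, all $j$ and all $d$.
\end{proposition}

\begin{proof}
Since $\Gamma_1$ is finitely generated, $\pi$ is the quotient of $\Gamma_0$ by finitely many relators $w_1,\dots,w_r$. They define an equivariant map $w:Y_0\to G^r$ whose fibre over the identity is $\Hom(\pi,G)$. Thus $I_0$ is generated by $w^*\fn$, and $w^*$ induces a surjection of $G$-algebras
\[
R_0\otimes\Sym(\g^*)^{\otimes r}\ \twoheadrightarrow\ \gr R_0\,.
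\]
The source is finitely generated and has a good filtration, by Theorem~\ref{good}. By Corollary~\ref{gfd}, we have $\gfd(\gr R_0)\le c$ for some $c$.

Now $\Sym(\g^*)^{\otimes r_j}\otimes W$ has a good filtration for every $j$. So Lemma~\ref{gr} gives $H^s(G,\gr^dM_j)=0$ for $s>c$, for all $j$ and $d$. The same then holds for $M_j/I_j^dM_j$. Since $M_j$ is acyclic, the proposition follows from the long exact sequence.
\end{proof}

We also need to know that every geometric point of $\Spec H_0(D)$ comes from a representation of $\pi$. This is a version of Lafforgue's reconstruction of a representation from its pseudocharacter (see \cite[\S11]{La} and \cite[\S4]{BHKT}).

\begin{lemma}\label{nil}
The image of $\fa_0$ in $H_0(D)$ is nilpotent.
\end{lemma}

\begin{proof}
Let $x$ be a $\bar k$-point of $\Spec H_0(D)\subset Y_0/\!/G$, and let $\rho\in Y_0(\bar k)$ lie in the closed orbit over $x$. The two maps $Y_0\to Y_1$ given by $\rho\mapsto\rho d_0$ and $\rho\mapsto\rho d_1$ are equivariant closed embeddings, since $d_0s_0=d_1s_0=\mathrm{id}$. So $\rho d_0$ and $\rho d_1$ have closed orbits. They have the same image in $Y_1/\!/G$ by the choice of $x$. Hence $\rho d_0=g(\rho d_1)g^{-1}$ for some $g\in G(\bar k)$. Composing with $s_0$ gives $\rho=g\rho g^{-1}$, and therefore $\rho d_0=\rho d_1$.

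Thus $\rho$ factors through $\pi$, so $\fa_0\subset I_0$ vanishes at $x$. As $H_0(D)$ is a finitely generated algebra, the lemma follows from the Nullstellensatz.
\end{proof}

\subsection{Proof of Theorem~\ref{tech} over a field}
We verify the conditions of Proposition~\ref{filt} for $F^d=I^dM$.

\smallskip
(a) The image of $I_0$ in $H_0(R)$ is zero, so this is Lemma~\ref{AR}(2).

\smallskip
(b) By Proposition~\ref{unif} and \eqref{ssA}, the group $H_i\Cs(I^dM)$ has a filtration of length at most $c+2$, natural in $d$. Its graded pieces are subquotients of
\[
H_{i+s}\big(H^s(G,I^d_\bullet M_\bullet)\big)\,,\qquad 0\le s\le c+1\,.
\]
Since $c$ does not depend on $d$, it suffices to show that each of these towers is pro-zero. For $s>0$, this follows from Lemma~\ref{FF}(2), applied in simplicial degree $i+s$.

Let $s=0$ and $i\ge0$, and fix $d_0$. By Theorem~\ref{CFG}(1) and Lemma~\ref{nil}, we may apply Lemma~\ref{AR}(2) to the $D$-module $M^G$ and the ideal $\fa$. It gives $r\ge d_0$ such that
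\[
H_i(\fa^rM^G)\to H_i(\fa^{d_0}M^G)
\]
vanishes. By Lemma~\ref{FF}(1), we have $(I_i^dM_i)^G\subset\fa_i^rM_i^G$ for large $d$. An $i$-cycle of $(I^dM)^G$ is then a cycle of $\fa^rM^G$. It is therefore a boundary in $\fa^{d_0}M^G\subset(I^{d_0}M)^G$, as required.

\smallskip
(c) Fix $d$. By Lemma~\ref{gr}, every term of the complex $\gr^dM$ is a finite direct sum of $(R_0,G)$-modules of the form
\[
\gr^aR_0\otimes\Sym^{b_1}(\g^*)\otimes\cdots\otimes\Sym^{b_l}(\g^*)\otimes W\,,
\]
with $a\ge0$, all $b_\nu\ge1$, and $a+b_1+\cdots+b_l=d$. There are finitely many such modules, and each is finite over $R_0$. Let $P$ be their direct sum. Proposition~\ref{lin}, with $A=R_0$, shows that $\gr^dM$ is convergent. \qed

\subsection{Proof of Theorem~\ref{tech} over an arbitrary ring}
First let $k=k_0:=\Z[1/N_G]$. We claim that each $T_i^m(M)$ is a finitely generated $D_0$-module. By Lemma~\ref{AR}(1), each $H_t(M)$ is a finite $(R_0,G)$-module. So $H_{i+1}\Cs(M/\tau_mM)$ is finitely generated over $D_0$, by \eqref{ssB} and Theorem~\ref{CFG}(1). The module $H_i\Cs(M)=H_i(M^G)$ is finitely generated over $D_0$, again by Theorem~\ref{CFG}(1) and Lemma~\ref{AR}(1). The claim now follows from \eqref{les}.

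Over $\Q$ all $G$-modules are acyclic, so $T_i^m(M)\otimes\Q=0$ for $m\ge i$. For such $m$, the module $T_i^m(M)$ is therefore killed by an integer $e\ge1$ prime to $N_G$. The complex $M/eM$ is an iterated extension of the complexes $M\otimes\F_p$ with $p\mid e$. These are convergent by the field case, so $M/eM$ is convergent. Apply Lemma~\ref{ext} to
\[
0\to M\xrightarrow{\ e\ }M\to M/eM\to0\,.
\]
For some $m'$, the image of $T_i^{m'}(M)$ in $T_i^m(M)$ lies in $e\,T_i^m(M)=0$. So $M$ is convergent over $k_0$.

Now let $k$ be any $k_0$-algebra, and keep the notation $M$ for the complex over $k_0$. Both $\tau_mM$ and $M/\tau_mM$ are termwise torsion-free. Hence $(\tau_mM)\otimes k$ is a subcomplex of $M\otimes k$, and
\[
\tau_{m+1}(M\otimes k)\ \subset\ (\tau_mM)\otimes k\ \subset\ \tau_m(M\otimes k)\,.
\]
By the universal coefficient theorem, $H_i\Cs((\tau_mM)\otimes k)$ is naturally an extension of $\Tor_1^{k_0}(T^m_{i-1}(M),k)$ by $T_i^m(M)\otimes k$. Both of these towers are pro-zero, so $M\otimes k$ is convergent. This proves Theorem~\ref{tech}, and with it Theorem~\ref{main}. \qed

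\begin{proof}[Proof of Corollary~\ref{cor}]
By Theorem~\ref{main}, the derived sections of $\cW$ are computed by $M^G$. This complex lies in non-negative homological degrees, which gives (1). By right exactness of the functor tensor product,
\[
H_0(D)=k[\pi]\otimes_\fG\cO(G^\bullet)^G=\varinjlim_{F\to\pi}\cO(\Hom(F,G))^G,
\]
where $F$ runs over the finitely generated free groups. This colimit is the definition of $\Exc(\pi,G)$, which gives (2). The complex $M^G$ over $k$ is obtained by base change from a complex of flat $k_0$-modules. This proves the first part of (3). The second follows from Theorem~\ref{CFG}(1) and Lemma~\ref{AR}(1).
\end{proof}

\begin{remark}
Convergence of $R$ shows that the tower $\{\Cs(R/\tau_mR)\}$ gives a spectral sequence
\[
H^s(G,\HR_t(\Gamma,G))\ \Rightarrow\ \HX_{t-s}(\Gamma,G)
\]
with a finite filtration in each total degree. All terms with $s>t$ must cancel. For $G=\GL_n$, the edge map $\HX_0\to\HR_0^G$ is \eqref{class}. So an invariant function on $\Rep_n(\pi)$ is a polynomial in characters exactly when it is a permanent cycle. The kernel of \eqref{class} is assembled from subquotients of the groups $H^t(\GL_n,\HR_t)$ with $t\ge1$.
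\end{remark}

\begin{remark}
The derived character map of \cite{BR} associated with $P\in\cO(G)^G$ is induced by the functions $P(g_0g_1\cdots g_m)$, which are invariant under conjugation. It therefore factors as
\[
\HC_i(k[\Gamma])\to\HX_i(\Gamma,G)\cong H^{-i}(\Loc_G(X),\cO)\to\HR_i(\Gamma,G)\,.
\]
\end{remark}

\section{Determinants and Examples}\label{S5}

In this section we make Theorem~\ref{main} explicit for $\GL_n$ in degree zero, and for spheres in the lowest positive degree. We then show that some assumption on $k$ is necessary.

\subsection{Determinants and Cayley--Hamilton algebras}\label{sdet}
We recall the definitions from \cite[\S1]{Ch}. An $n$-dimensional \emph{determinant} of a monoid $\pi$ over a commutative $k$-algebra $B$ is a multiplicative polynomial law $\Delta:B[\pi]\to B$ that is homogeneous of degree $n$. Determinants are represented by a $k$-algebra $\Det_n(\pi)$, which is the abelianization of the $n$-th divided power of $k[\pi]$. Let $\CH_n(\pi)$ be the quotient of $\Det_n(\pi)[\pi]$ by the Cayley--Hamilton identity of the universal determinant and its polarizations. Every determinant factors through its Cayley--Hamilton quotient.

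For the free monoid on $x_1,\dots,x_m$, the theorems of Donkin \cite{Do}, Zubkov \cite{Zu} and Vaccarino \cite{Va2} (see also \cite{DP}) state that, over $\Z$,
\begin{equation}\label{free}
\Det_n\,\cong\,\cO(\mathrm{Mat}_n^m)^{\GL_n}\,,\qquad
\CH_n\,\cong\,\big(\cO(\mathrm{Mat}_n^m)\otimes\mathrm{Mat}_n\big)^{\GL_n}.
\end{equation}
The first ring is generated by the coefficients $e_j(w)$ of the characteristic polynomials of the words $w$ in the $x_i$. Both sides of \eqref{free} commute with base change.

\begin{proof}[Proof of Theorem~\ref{GL}]
In a Cayley--Hamilton algebra, an element with invertible determinant is invertible, and its inverse is a polynomial in that element. So passing from the free monoid to the free group amounts to inverting the elements $\det(x_i)$ in $\Det_n$ and $\CH_n$. By \eqref{free}, we get natural isomorphisms
\[
\Det_n(\Gamma_j)\cong D_j\,,\qquad \CH_n(\Gamma_j)\cong(R_j\otimes\mathrm{Mat}_n)^{\GL_n}.
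\]
The module $\mathrm{Mat}_n$ has a good filtration. By Theorem~\ref{main}, it remains to show that $\Det_n$ and $\CH_n$ preserve the reflexive coequalizer $\Gamma_1\rightrightarrows\Gamma_0\to\pi$.

Let $\Delta$ be a determinant of $\Gamma_0$ with $\Delta d_0=\Delta d_1$. After any extension of scalars, two elements of $B[\Gamma_0]$ with the same image in $B[\pi]$ have the form $d_0(u)$ and $d_1(u)$. So $\Delta$ descends uniquely to $\pi$, which proves the claim for $\Det_n$. Tensor products preserve reflexive coequalizers, so $\Det_n(\pi)[\pi]$ is the coequalizer of the corresponding algebras for $\Gamma_1$ and $\Gamma_0$. The Cayley--Hamilton ideal for $\Gamma_0$ maps onto the one for $\pi$. This proves the claim for $\CH_n$.

Finally, let $\pi=\Z^d$. The algebra $k[\pi]$ is commutative and free over $k$, so
\[
\Det_n(\pi)=(k[\pi]^{\otimes n})^{S_n}=\cO(T^d)^{S_n}.
\]
The universal determinant is $a\mapsto a^{\otimes n}$, which is the determinant of the universal diagonal representation. Hence this isomorphism is given by restriction to $T$.
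\end{proof}

\subsection{Spheres}\label{ssph}
For $X=S^q$ with $q\ge2$, we take $\Gamma$ to be the free simplicial group on one generator $x$ of degree $q-1$ with trivial faces. Then $\Gamma_j$ is trivial for $j<q-1$, and $\Gamma_q$ is free on $x_l=s_lx$ for $0\le l\le q-1$. The face $d_i$ sends $x_{i-1}$ and $x_i$ to $x$, and sends the other generators to $1$.

\begin{proposition}
The isomorphism \eqref{sph} holds for all $q\ge2$ and $n\ge1$.
\end{proposition}

\begin{proof}
Let $J_j\subset D_j$ be the ideal of the trivial representation, and put $J=J_{q-1}$. By Theorem~\ref{main}, the group in question is $J/\partial J_q$, where $\partial=\sum(-1)^id_i$. Put $u=x-1$ and $u_l=x_l-1$, viewed as matrices. The group $J/J^2$ is free on $e_1(u),\dots,e_n(u)$. For $f,f'\in J$ we have $\partial(f(x_0)f'(x_1))=-ff'$, so $J^2\subset\partial J_q$.

Each $d_i$ is a ring homomorphism, so $\partial$ induces a map $J_q/J_q^2\to J/J^2$. By Donkin's theorem, the source is spanned by the elements $e_j(w)$, where $w$ is a nonempty word in the $u_l$. If $w$ involves just one letter, then two terms of $\partial e_j(w)$ cancel and the others vanish. If $w$ involves exactly two consecutive letters and has length $\ell\ge2$, then $\partial e_j(w)=\pm e_j(u^\ell)$. In all other cases $\partial e_j(w)=0$.

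Taking the part linear in the $e_i(u)$ of the identity
\[
\prod_{\zeta^\ell=1}\det(1-\zeta tu)\,=\,\det(1-t^\ell u^\ell)\,,
\]
we find $e_j(u^\ell)\equiv\pm\,\ell\,e_{j\ell}(u)$ modulo $J^2$, where $e_m=0$ for $m>n$. So $J/\partial J_q$ is generated by $e_1,\dots,e_n$, subject to the relations $\ell e_m=0$ for the divisors $\ell\ge2$ of $m$. The generator $e_1$ has infinite order. The generator $e_m$ has order $p$ if $m=p^r$ with $r\ge1$, and is zero if $m$ has two distinct prime factors.
\end{proof}

Over $\F_p$, the corresponding group has dimension $1+\lfloor\log_pn\rfloor$, by the universal coefficient theorem. This is unbounded as $n\to\infty$, while $\HC_{q-1}(\F_p[\Gamma])$ is finite-dimensional. So in characteristic $p$ the derived invariants do not stabilize in a fixed degree, and they are not generated by the derived traces. The missing classes come from the coefficients $e_{p^r}$ of the characteristic polynomial.

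\subsection{The assumption on the base ring}
The fundamental group of $G$ is already an obstruction in the setting of \cite{FS}. Here is the simplest instance.

\begin{proposition}\label{pgl}
Let $k$ be a field of characteristic $2$, $G=\PGL_2$ and $X=S^2$. Then $\HX_0(\Gamma,G)=k$, whereas $H^0(\Loc_G(X),\cO)$ has dimension $2$.
\end{proposition}

\begin{proof}
The first statement holds because $\Gamma_0$ is trivial. The complex $R$ is the bar complex of $\cO(G)$, so $H_t(R)=\Tor_t^{\cO(G)}(k,k)=\Lambda^t\g^*$. The module $\mathrm{Mat}_2$ is acyclic, and its invariants are the scalars, which have trace zero. From the exact sequences
\[
0\to\g^*\to\mathrm{Mat}_2\xrightarrow{\ \mathrm{tr}\ }k\to0\,,\qquad 0\to k\to\mathrm{Mat}_2\to\g\to0
\]
we get $H^0(G,\g^*)=H^1(G,\g^*)=k$ and $H^s(G,\g^*)=0$ for $s>1$, while $H^*(G,\g)=0$. Moreover $\Lambda^2\g^*\cong\g$ and $\Lambda^3\g^*\cong k$.

Since $R$ has bounded homology, $H_*\Cp(R)$ is computed by \eqref{ssB} for $R/\tau_3R$. The nonzero terms have $s\le1$, so there are no differentials. Total degree zero receives $H^0(G,k)$ and $H^1(G,\g^*)$.
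\end{proof}

\begin{remark}
We do not know whether Theorem~\ref{main} holds at the bad primes that do not divide the order of $\pi_1(G_{\rm der})$, as the results of \cite{FS} suggest. Our proof requires a good filtration on $\Sym(\g^*)$, so a different filtration of $R$ would be needed there. We also do not know whether the assumption that $X$ has finite type can be removed.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AJ} H.~H. Andersen and J.~C. Jantzen, \emph{Cohomology of induced representations for algebraic groups}, Math. Ann. \textbf{269} (1984), 487--525.

\bibitem{BR} Yu. Berest and A.~C. Ramadoss, \emph{Derived character maps of group representations}, arXiv preprint, October 2022.

\bibitem{BRY} Yu. Berest, A.~C. Ramadoss and W.-K. Yeung, \emph{Representation homology of topological spaces}, Int. Math. Res. Not. IMRN (2022), no.~6, 4093--4180.

\bibitem{BHKT} G. B\"ockle, M. Harris, C. Khare and J.~A. Thorne, \emph{$\hat G$-local systems on smooth projective curves are potentially automorphic}, Acta Math. \textbf{223} (2019), 1--111.

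\bibitem{Ch} G. Chenevier, \emph{The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings}, in Automorphic forms and Galois representations, Vol.~1, London Math. Soc. Lecture Note Ser. \textbf{414}, 2014, 221--285.

\bibitem{DP} C. De Concini and C. Procesi, \emph{The invariant theory of matrices}, University Lecture Series \textbf{69}, Amer. Math. Soc., 2017.

\bibitem{Do} S. Donkin, \emph{Invariants of several matrices}, Invent. Math. \textbf{110} (1992), 389--401.

\bibitem{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem{FvdK} V. Franjou and W. van der Kallen, \emph{Power reductivity over an arbitrary base}, Doc. Math., Extra volume in honour of A.~A. Suslin (2010), 171--195.

\bibitem{GLR} D. Gaitsgory, K. Lin and W. Reeves, \emph{On the excursion algebra}, arXiv:2602.11343.

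\bibitem{Ja} J.~C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Math. Surveys Monogr. \textbf{107}, Amer. Math. Soc., 2003.

\bibitem{vdK} W. van der Kallen, \emph{Good Grosshans filtration in a family}, in Autour des sch\'emas en groupes III, Panor. Synth\`eses \textbf{47}, Soc. Math. France, 2015, 111--129.

\bibitem{Kan} D.~M. Kan, \emph{A relation between CW-complexes and free c.s.s. groups}, Amer. J. Math. \textbf{81} (1959), 512--528.

\bibitem{La} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018), 719--891.

\bibitem{Ne} A. Neeman, \emph{Non-left-complete derived categories}, Math. Res. Lett. \textbf{18} (2011), 827--832.

\bibitem{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. \textbf{19} (1976), 306--381.

\bibitem{TvdK} A. Touz\'e and W. van der Kallen, \emph{Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J. \textbf{151} (2010), 251--278.

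\bibitem{Va1} F. Vaccarino, \emph{Linear representations, symmetric products and the commuting scheme}, J. Algebra \textbf{317} (2007), 634--641.

\bibitem{Va2} F. Vaccarino, \emph{Generalized symmetric functions and invariants of matrices}, Math. Z. \textbf{260} (2008), 509--526.

\bibitem{WE} C. Wang-Erickson, \emph{Algebraic families of Galois representations and moduli spaces}, Math. Ann. \textbf{371} (2018), 1615--1681.

\bibitem{Zh} X. Zhu, \emph{Coherent sheaves on the stack of Langlands parameters}, arXiv:2008.02998.

\bibitem{Zu} A.~N. Zubkov, \emph{On a generalization of the Razmyslov--Procesi theorem}, Algebra and Logic \textbf{35} (1996), 241--254.

\end{thebibliography}

\end{document}
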